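\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\im}{\mathrm i}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\kk}{\mathsf k}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\ee}{\mathsf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Stable capillary-gravity Stokes waves\\ of large amplitude in finite depth}
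\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional capillary-gravity water waves equations in finite depth have periodic traveling waves of large amplitude which are spectrally stable under all longitudinal perturbations, localized or periodic with any period. For localized perturbations the linearized flow is bounded for all times, up to a slow modulation of the phase. For large Bond number we find the exact threshold: long waves whose troughs penetrate a fraction $a$ of the depth are stable if $a<a_*=0.879\ldots$ and unstable if $a>a_*$. This follows from a necessary and sufficient condition for the stability of periodic waves close to a nondegenerate solitary wave, in which neither the amplitude nor the slope is assumed to be small.
\end{abstract}

\tableofcontents

\section{Introduction}

Most rigorous results on the stability of periodic traveling water waves, or Stokes waves, say that they are unstable. For pure gravity waves of small amplitude, the long-wave instability discovered by Benjamin and Feir \cite{BF} was proved by Bridges--Mielke \cite{BrM} and Nguyen--Strauss \cite{NS}, and its spectrum was determined by Berti--Maspero--Ventura \cite{BMV1,BMV3}. In shallow water this instability is absent, but there are unstable isolas away from the origin \cite{HY,BCMV}.

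Surface tension can have a stabilizing effect. Djordjevic--Redekopp \cite{DR} and Ablowitz--Segur \cite{AS} predicted for which depths and capillarities small waves are modulationally stable. Their diagram was justified by Hur--Yang \cite{HY2}, Sun--Wahl\'en \cite{SW} and Hsiao--Maspero \cite{HM}. The last paper computes the four eigenvalues near the origin, and raises the problem of describing the whole spectrum. Sun and Wahl\'en showed that in one part of the diagram the whole spectrum of a sufficiently small wave is purely imaginary. All these works perturb the flat surface. They leave open whether any periodic water wave is stable outside the weakly nonlinear regime.

In this paper we answer this question affirmatively, at the spectral and at the linear level.

\paragraph{Stable waves of large amplitude.}
We set gravity equal to $1$ and place the bottom at height $-1$, so that the surface tension $\kappa$ is the Bond number. Given a periodic traveling wave, let $\cL$ be the linearized operator in the frame of the wave, see \eqref{L}, acting on perturbations defined on the whole line. The wave is \emph{spectrally stable} if $\sigma(\cL)\subset\im\R$. By Bloch--Floquet theory this also excludes exponentially growing modes of any period. The wave is \emph{linearly stable} if the linearized flow satisfies the uniform bound \eqref{bound}.

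Let $a_*=0.879\ldots$ be the unique solution in $(0,1)$ of
\begin{equation}\label{astar}
(3a-1)\artanh\sqrt a=3\sqrt a .
\end{equation}
Below, $L$ is the period in the conformal variable. It differs from the wavelength by a quantity which stays bounded as $L\to\infty$.

\begin{theorem}[Large amplitude]\label{thm:main}
Let $a\in(0,1)\setminus\{a_*\}$ and $\delta>0$. There is $\kappa_0$ such that, for every $\kappa\ge\kappa_0$ and every $L\ge L_0(a,\delta,\kappa)$, the water waves equations have a smooth Stokes wave of period $L$ with the following properties. Its mean and maximal depths are within $\delta$ of $1$, its minimal depth is within $\delta$ of $1-a$, and
\begin{itemize}
\item[(i)] if $a<a_*$, it is spectrally and linearly stable;
\item[(ii)] if $a>a_*$, the spectrum of $\cL$ meets the half-plane $\{\mathrm{Re}\,\lambda>0\}$.
\end{itemize}
\end{theorem}

The same method applies to the whole range of strong surface tension, for lower amplitudes.

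\begin{theorem}[Any Bond number above $1/3$]\label{thm:kdv}
Let $\kappa>1/3$. For every sufficiently small $a>0$ there is a solitary wave of depression with speed $\sqrt{1-a}$ and amplitude $a(1+o(1))$, which is the limit as $L\to\infty$ of Stokes waves of period $L$. For all sufficiently large $L$ these Stokes waves are spectrally and linearly stable.
\end{theorem}

We add some comments.
\begin{enumerate}
\item {\sc Size of the waves.} In Theorem \ref{thm:main}(i) the water can be eight times deeper under a crest than under a trough. To our knowledge these are the first periodic water waves with amplitude comparable to the depth which are proved to be stable for all Floquet exponents. Their slope is of order $\kappa^{-1/2}$.

\item {\sc A general criterion.} Both theorems follow from Theorem \ref{thm:full}, which concerns periodic waves close to a nondegenerate solitary wave of any amplitude and slope. Stability holds if and only if two quantities have the right signs. One is the derivative $P'(c)$ of the momentum of the solitary wave with respect to its speed. The other is an integral $I(L)$ which measures the interaction of neighboring troughs. We verify the hypotheses of the criterion only in the two regimes above.

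\item {\sc Benjamin--Feir eigenvalues.} The pair of eigenvalues responsible for modulational instability is, for every Floquet exponent $\mu\neq0$,
\[
\lambda^\pm(\mu)=\pm2\im\sqrt{-I(L)/P'(c)}\;\sin(\mu L/2)\,(1+o(1)),\qquad L\to\infty .
\]
This is the dispersion law of a chain of particles, as in the formal theory of soliton lattices of Gorshkov--Ostrovsky \cite{GO}.

\item {\sc Relation with \cite{HM,SW}.} There the period is fixed and the amplitude tends to zero, so that the spectrum can be compared with the explicit one of the flat surface. Here the amplitude is fixed, and the spectrum is not computed. We find two eigenvalues of negative energy, and show that they force all the others to be imaginary.

\item {\sc Relation with the theory of long periods.} Gardner \cite{Ga} showed, for several classes of equations, that long periodic waves inherit the instability of the limiting solitary wave. For dissipative problems Sandstede--Scheel \cite{SS} computed the small eigenvalues produced by the interaction of the tails. In a Hamiltonian problem the essential spectrum of the solitary wave lies on the imaginary axis and passes through the origin, so stability is not inherited automatically; compare \cite{YZ}. For Euler--Korteweg systems, which include our limit model as $\kappa\to\infty$, co-periodic stability and the modulation equations at long periods were studied by Benzoni-Gavage--Mietka--Rodrigues \cite{BMR1,BMR2}.

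\item {\sc What is not proved.} We make no claim of nonlinear stability, and $\kappa_0$, $L_0$ are not explicit. The perturbations are two-dimensional. Transverse instability is to be expected, see \cite{RT,Ha}.
\end{enumerate}

We finally mention some related work. Small solitary waves for $\kappa>1/3$ were constructed by Amick--Kirchg\"assner \cite{AK}, and their conditional stability was proved by Mielke \cite{Mi} and Buffoni \cite{Bu}. The sign condition on $P'(c)$ is that of Grillakis--Shatah--Strauss \cite{GSS}. The cnoidal waves of the Korteweg--de Vries equation are spectrally stable by integrability \cite{BD}. Recent results on small capillary-gravity waves in deep water are in \cite{HW,HMPS}.

\section{The full spectrum of long periodic capillary-gravity waves}\label{sec:2}

\paragraph{The water waves equations.}
The fluid occupies the region between the bottom and the graph of $\eta(t,x)$. If $\psi$ is the trace of the velocity potential and $G(\eta)$ is the Dirichlet--Neumann operator, the equations are
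\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+\kappa\Big(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x .
\end{equation}

\paragraph{Traveling waves.}
We map the strip $\R\times(-1,0)$ conformally onto the fluid, and denote by $\alpha$ the variable on its top side. Put $D=-\im\pa_\alpha$ and
\[
G:=D\tanh D,\qquad \cC:=D\coth D=1+D^2B(D),\qquad B(\xi)=\sum_{n\ge1}\frac{2}{\xi^2+n^2\pi^2}.
\]
The operator $B(D)$ is the convolution with the positive function $-\pi^{-1}\log(1-e^{-\pi|\alpha|})$, whose integral is $1/3$. We shall use the following form of the Cauchy--Riemann equations. Let $\vartheta+\im u$ be the trace on the top side of a holomorphic function of moderate growth which is real on the bottom side. Then
\begin{equation}\label{CR}
\vartheta_\alpha=\cC u .
\end{equation}
Thus the surface is a curve $z=x(\alpha)+\im y(\alpha)$ with $x_\alpha=1+\cC y$. We always require $x_\alpha>0$. Then the derivative of the conformal map has positive real part, the map is injective, and the surface is a graph. Write
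\[
z_\alpha=\rho^{1/2}e^{\im\theta},\qquad \pa_s:=\rho^{-1/2}\pa_\alpha,\qquad \kk:=\theta_s,\qquad p:=c/\rho ,
\]
so that $\kk$ is the curvature. The flow with velocity potential $-c\alpha$ is steady when the Bernoulli equation
\begin{equation}\label{F}
F(y):=\frac{c^2}{2}\Big(\frac1\rho-1\Big)+y-\kappa\kk=0
\end{equation}
holds. A decaying solution of \eqref{F} is a solitary wave of speed $c$. An $L$-periodic solution is a Stokes wave of \eqref{WW}, with wavelength $\ell=L+\int_0^Ly\,d\alpha$ and speed $cL/\ell$. The linear part of $F$ is the Fourier multiplier
\[
d(D),\qquad d(\xi):=1+\kappa\xi^2-c^2\xi\coth\xi .
\]

\paragraph{Linearization.}
Let $\hat\eta$ be the perturbation of the profile, $v:=x_\alpha\hat\eta$, and let $\varphi$ be the good unknown of Alinhac. As we recall in Appendix \ref{app:lin}, the linearization of \eqref{WW} in the frame of the wave is $\pa_t(v,\varphi)=\cL(v,\varphi)$, where
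\begin{equation}\label{L}
\cL=\begin{bmatrix}\pa_\alpha\circ p&G\\-\cM&p\,\pa_\alpha\end{bmatrix}
=\begin{bmatrix}0&1\\-1&0\end{bmatrix}\underbrace{\begin{bmatrix}\cM&-p\,\pa_\alpha\\ \pa_\alpha\circ p&G\end{bmatrix}}_{=:\,\mathcal B},
\qquad
\cM v:=\Big(\cos\theta+\frac{c^2\kk}{\rho}-\kappa\kk^2-\kappa\pa_s^2\Big)\big(\rho^{-1/2}v\big).
\end{equation}
This is the operator studied in \cite{HM}, with a different normalization of lengths. We regard it as an operator on $H^1\times H^{1/2}$ with domain $H^{5/2}\times H^2$. The operator $\cM$ is symmetric, of the form $-\kappa\pa_\alpha\rho^{-3/2}\pa_\alpha+\mathcal V(\alpha)$. We define
\begin{equation}\label{T0}
T_0:=\cM-p\,\cC\,p ,\qquad\text{which satisfies}\qquad T_0\,y_\alpha=0 .
\end{equation}

\paragraph{Bloch--Floquet expansions.}
Let the wave be $L$-periodic. For $|\mu|\le\pi/L$ let $H^m_\mu$ be the space of locally $H^m$ functions with $f(\alpha+L)=e^{\im\mu L}f(\alpha)$, normed over one period. Let $\cL_\mu$ be the realization of $\cL$ on these spaces. By ellipticity $\cL_\mu-\lambda$ is Fredholm of index zero, and after conjugation by $e^{\im\mu\alpha}$ it is analytic in $\mu$. Hence $\sigma(\cL)$ is the union of the sets of eigenvalues of the operators $\cL_\mu$.

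If $\mu\ne0$, then $D$ is invertible, with $\|D^{-1}\|=1/|\mu|$. Eliminating $\varphi$ we obtain
\begin{equation}\label{second}
\Pi v_{tt}-\im\Gamma v_t+T_0v=0,\qquad \Pi:=G^{-1}=\cC D^{-2},\qquad \Gamma:=p\,\cC D^{-1}+\cC D^{-1}p .
\end{equation}
So $\lambda=\im\omega$ is an eigenvalue of $\cL_\mu$ if and only if the operator
\begin{equation}\label{pencil}
T(\omega):=T_0+\omega\Gamma-\omega^2\Pi
\end{equation}
has a kernel in $H^1_\mu$. The operators $T_0,\Gamma,\Pi$ are symmetric, and $\Pi>0$.

The phase of a periodic wave may drift under a perturbation. Following Rodrigues \cite{Ro}, we measure perturbations modulo slow modulations of the phase:
\[
\|v\|_{\rm mod}^2:=\inf\Big\{\|v-\phi\,y_\alpha\|_{H^1(\R)}^2+\|\phi_\alpha\|_{L^2(\R)}^2\ :\ \phi\in L^2(\R),\ \operatorname{supp}\hat\phi\subset[-\pi/L,\pi/L]\Big\}.
\]
We call the wave \emph{linearly stable} if there is $C$ such that every solution $(v,\varphi)\in C(\R;H^1(\R)\times H^{1/2}(\R))$ of the linearized equations satisfies
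\begin{equation}\label{bound}
\sup_{t\in\R}\Big(\|v(t)\|_{\rm mod}+\|G^{-1/2}v_t(t)\|_{L^2}\Big)\le C\Big(\|v(0)\|_{H^1}+\|G^{1/2}\varphi(0)\|_{L^2}\Big).
\end{equation}

\paragraph{Solitary waves.}
Let $H^{m,\beta}$ be the space of functions $f$ with $\cosh(\beta\alpha)f\in H^m(\R)$. The index $20$ below is simply a large enough number.

\begin{definition}\label{def:sol}
An even solution $y_*\neq0$ of \eqref{F}, with speed $c>0$ and $x_\alpha>0$, is a \emph{nondegenerate solitary wave with rate} $\beta\in(0,\pi/2)$ if
\begin{itemize}
\item[(S1)] $d(\xi)>0$ for all $\xi\in\R$;
\item[(S2)] $y_*$ lies on a $C^1$ curve $c\mapsto y(c)\in H^{20,\beta}$ of even solutions of \eqref{F};
\item[(S3)] the operator $T_*$, given by \eqref{T0} at $y_*$ and acting on $L^2(\R)$, has a simple negative eigenvalue and kernel spanned by $y_*'$, and the rest of its spectrum is positive and bounded away from $0$.
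\end{itemize}
Its \emph{momentum} and its \emph{interaction function} are
\begin{equation}\label{PI}
P(c):=c\int_\R y(c)\,\cC y(c)\,d\alpha,\qquad
I(L):=-\int_\R\big(d(D)y_*'\big)(\alpha)\,y_*'(\alpha-L)\,d\alpha .
\end{equation}
\end{definition}

The next lemma is proved in Appendix \ref{app:lin}. A star denotes a quantity computed at $y_*$.

\begin{lemma}\label{lem:id}
Let $y_*$ be a nondegenerate solitary wave.
\begin{itemize}
\item[(i)] $DF(y_*)$ is an isomorphism from the even functions of $H^{16}(\R)$ onto those of $H^{14}(\R)$.
\item[(ii)] Let $q_*:=\int_{-\infty}^\alpha p_*y_*'$ and $\gamma_*:=p_*\cC y_*+\cC q_*$. There is a real even function $\ww\in H^{19,\beta}$ such that
\begin{equation}\label{mass}
T_*\ww=\gamma_*,\qquad P'(c)=\int_\R y_*\cC y_*\,d\alpha+\int_\R\gamma_*\ww\,d\alpha .
\end{equation}
\end{itemize}
\end{lemma}

\noindent{\bf Notation.} Constants $C$ may depend on the solitary wave, but not on $L$, $\mu$ or $\omega$ unless we say so. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $\mu$ and $\omega$. We write $\la\cdot,\cdot\ra$ for the $L^2$ product over one period, linear in the first argument, and $E_n(\alpha):=e^{-\beta|\alpha-nL|}$.

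\medskip
The following is the general form of our result.

\begin{theorem}[Complete stability criterion]\label{thm:full}
Let $y_*$ be a nondegenerate solitary wave with speed $c$ and rate $\beta$, and assume $P'(c)\ne0$. There is $L_0$ such that, for $L\ge L_0$, equation \eqref{F} has a smooth, even, $L$-periodic solution $y_L$ with $x_\alpha>0$ and
\begin{equation}\label{close}
\Big\|y_L-\sum_{n\in\Z}y_*(\cdot-nL)\Big\|_{H^{16}(\R/L\Z)}\le CL^{1/2}e^{-\beta L}.
\end{equation}
If $L\ge L_0$ and $|I(L)|\ge e^{-3\beta L/2}$, then the following holds for the wave $y_L$.
\begin{enumerate}
\item For $0<|\mu|\le\pi/L$, the operator $\cL_\mu$ has two eigenvalues $\pm\im\omega_\mu(1+o(1))$, where
\begin{equation}\label{ommu}
\omega_\mu^2:=-\frac{4I(L)}{P'(c)}\sin^2\frac{\mu L}{2}.
\end{equation}
\item If $P'(c)<0$ and $I(L)>0$, the wave is spectrally and linearly stable.
\item In all the other cases $\sigma(\cL)$ meets $\{\mathrm{Re}\,\lambda>0\}$.
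\end{enumerate}
\end{theorem}

\paragraph{Ideas and scheme of proof.}
Equation \eqref{second} conserves the energy $\la T_0v,v\ra+\la\Pi v_t,v_t\ra$. On each Bloch space this form has at most two negative directions. If we can find two imaginary eigenvalues whose eigenvectors have negative energy, then the energy is positive on an invariant complement, and no eigenvalue can leave the imaginary axis. This use of Krein signatures is classical, see \cite{HK,LZ}.

The two eigenvalues come from the translations of the individual troughs, and are exponentially small in $L$. The difficulty is that they are not isolated: long surface waves give eigenvalues of order $|\mu|$, and $\mu$ can be arbitrarily small. We therefore compare $\omega$ with $\mu$. For $|\omega|\ll|\mu|$, the operator $T(\omega)$ is a small perturbation of $T_0$, which does have a spectral gap. All errors must then vanish at $\mu=0$ to the right order. To achieve this we split the exact translation mode of the periodic wave into localized pieces, and multiply the pieces by Bloch phases (Section \ref{sec:3}). In Section \ref{sec:4} we reduce \eqref{pencil} to a scalar equation, and in Section \ref{sec:5} we conclude. The solitary waves needed for Theorems \ref{thm:main} and \ref{thm:kdv} are constructed in Appendix \ref{app:sol}.

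\section{Periodic Waves Close to a Solitary Wave}\label{sec:3}

For a function $f$ on $\R$ with exponential decay we set
\[
f_\mu:=\sum_{n\in\Z}e^{\im\mu nL}f(\cdot-nL).
\]
This operation commutes with Fourier multipliers and with multiplication by $L$-periodic functions. Moreover
\begin{equation}\label{poisson}
\la f_\mu,g_\mu\ra=\sum_{n\in\Z}e^{\im\mu nL}\int_\R f(\alpha-nL)\overline{g(\alpha)}\,d\alpha .
\end{equation}
We write $\operatorname{Per}f$ for $f_\mu$ with $\mu=0$. We shall also use that the symbol of $\cC$ is Lipschitz. It follows that, if $\chi$ is a fixed smooth cutoff dilated to scale $L$, then $[\cC,\chi]$ has norm $O(1/L)$ on every $H^m$.

\begin{lemma}\label{lem:exist}
For large $L$ there is a smooth, even, $L$-periodic solution $y_L$ of \eqref{F} satisfying \eqref{close}.
\end{lemma}

\begin{proof}
Put $Y:=\operatorname{Per}y_*$. We have $F(y)=\Phi(Jy)$, where $Jy=(y,y_\alpha,y_{\alpha\alpha},\cC y,\cC y_\alpha)$ and $\Phi$ is analytic with $\Phi(0)=0$. For $|\alpha|\le L/2$ write $JY=Jy_*+\zeta$, with $\zeta=\sum_{n\neq0}Jy_*(\cdot-nL)=O(e^{-\beta(L-|\alpha|)})$. Since $\Phi(Jy_*)=0$,
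\[
F(Y)=D\Phi(0)\zeta+O\big(E_0|\zeta|+|\zeta|^2\big),\qquad D\Phi(0)\zeta=\sum_{n\neq0}O(E_n^2).
\]
Thus $F(Y)=O(e^{-\beta L})$. The same holds for the derivatives, so $\|F(Y)\|_{H^{14}(\R/L\Z)}\le CL^{1/2}e^{-\beta L}$.

Next we build a right inverse of $DF(Y)$. Choose even cutoffs at scale $L$ as follows. The function $\chi$ equals $1$ for $|\alpha|\le L/8$ and vanishes for $|\alpha|\ge L/4$. The function $\chi_1$ equals $1$ for $|\alpha|\le L/4$ and vanishes for $|\alpha|\ge L/3$. The function $\chi_2$ is periodic, vanishes for $|\alpha|\le L/16$, and equals $1$ for $L/8\le|\alpha|\le L/2$. For even periodic $f$ put
\[
Rf:=\operatorname{Per}\big(\chi_1DF(y_*)^{-1}(\chi f)\big)+\chi_2\,d(D)^{-1}\big(f-\operatorname{Per}(\chi f)\big).
\]
By Lemma \ref{lem:id} and (S1), $R:H^{14}\to H^{16}$ is bounded uniformly in $L$. The coefficients of $DF(Y)$ are exponentially close to those of $DF(y_*)$ on the support of $\chi_1$, and to those of $d(D)$ on the support of $\chi_2$. The commutators with the cutoffs are $O(1/L)$, and $[\cC,\chi_1]$ produces only exponentially decaying tails outside $|\alpha|\le L/2$. Hence $DF(Y)R=\mathrm{Id}+o(1)$ on the even functions of $H^{14}(\R/L\Z)$.

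The equation $F(Y+Rg)=0$ is now solved by contraction, with $\|g\|_{H^{14}}\le C\|F(Y)\|_{H^{14}}$. This gives \eqref{close}, and $x_\alpha>0$ follows. Finally, \eqref{F} expresses $\theta_\alpha$ in terms of $y$ and $\rho$, and $\pa_\alpha\log\rho=2\cC\theta$ by \eqref{CR}. Smoothness follows by induction.
\end{proof}

From now on $p,T_0,\Gamma$ are computed at $y_L$. Fix an even cutoff $\chi^\flat$ at scale $L$, supported in $[-L,L]$, with $\operatorname{Per}\chi^\flat=1$. Define
\[
y^\flat:=y_*+\chi^\flat\,(y_L-\operatorname{Per}y_*),\qquad \vv:=\pa_\alpha y^\flat,\qquad q:=\int_{-\infty}^\alpha p\,\vv,\qquad \gamma:=p\,\cC y^\flat+\cC q .
\]
The function $\vv$ is odd, while $y^\flat,q,\gamma$ are even. The point of this definition is that $\operatorname{Per}\vv=y_L'$ exactly. Hence, by \eqref{T0},
\begin{equation}\label{exact}
\operatorname{Per}(T_0\vv)=0 .
\end{equation}
We call a function on $\R$ \emph{negligible} if it is bounded by
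\[
CL^Ce^{-\beta L}\,W(\alpha),\qquad W(\alpha):=e^{-\beta(|\alpha|-L)_+},
\]
together with the few derivatives that are needed. If $f$ is negligible, then $\|f_\mu\|_{L^2_\mu}\le CL^Ce^{-\beta L}$.

\begin{lemma}\label{lem:negl}
The functions $y^\flat-y_*$, $\ T_0\vv$, $\ \gamma-\gamma_*$ and $T_0\ww-\gamma_*$ are negligible.
\end{lemma}

\begin{proof}
The first one is negligible by \eqref{close}. Let $\mathsf a$ be one of the coefficients $\rho^{-3/2},\mathcal V,p$ of $T_0$. It is an analytic function of finitely many derivatives of $y$ and $\cC y$. So \eqref{close} gives
\[
|\mathsf a-\mathsf a_*|\le C\sum_{n\ne0}E_n+CL^{1/2}e^{-\beta L},
\]
and the product of $\mathsf a-\mathsf a_*$ with a function which is $O(E_0)$ is negligible. Since $\beta<\pi$, the operator $\cC$ preserves the weights $E_0$ and $W$. Writing $p\,\cC p-p_*\cC p_*=(p-p_*)\cC p+p_*\cC(p-p_*)$, we see that $(T_0-T_*)g$ is negligible whenever $g$ and its derivatives are $O(E_0)$. We also see that $T_0$ preserves negligible functions. As $T_*y_*'=0$ and $T_*\ww=\gamma_*$, this proves the claim for $T_0\vv$ and $T_0\ww-\gamma_*$. Finally $p\vv-p_*y_*'$ is odd and negligible, so its primitive $q-q_*$ is negligible, and so is $\gamma-\gamma_*$.
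\end{proof}

\begin{lemma}\label{lem:inter}
For $0<|\mu|\le\pi/L$ we have $D^{-1}\vv_\mu=\im y^\flat_\mu$ and $\Gamma\vv_\mu=\im\gamma_\mu$. Moreover
\begin{gather}
\|T_0\vv_\mu\|_{L^2_\mu}+|\la\Gamma\vv_\mu,\vv_\mu\ra|\le C|\mu|L^Ce^{-\beta L},\label{first}\\
\la T_0\vv_\mu,\vv_\mu\ra=-4I(L)\sin^2\frac{\mu L}{2}+O\big(\mu^2L^Ce^{-2\beta L}\big).\label{band}
\end{gather}
\end{lemma}

\begin{proof}
The two identities follow from $\vv=\pa_\alpha y^\flat$ and $p\vv=\pa_\alpha q$. By \eqref{exact},
\[
T_0\vv_\mu=\sum_n(e^{\im\mu nL}-1)(T_0\vv)(\cdot-nL).
\]
Since $|e^{\im\mu nL}-1|\le|\mu n|L$ and $T_0\vv$ is negligible, this gives the first bound in \eqref{first}. For the second one, let $g_n:=\int\gamma(\cdot-nL)\vv$. By parity $g_{-n}=-g_n$, so \eqref{poisson} gives $\la\Gamma\vv_\mu,\vv_\mu\ra=-2\sum_{n\ge1}g_n\sin(\mu nL)$. Both $\gamma$ and $\vv$ are $O(E_0)$ up to negligible functions, hence $\sum_{n\ge1} n|g_n|\le CL^Ce^{-\beta L}$.

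We turn to \eqref{band}. Let $t_n:=\int(T_0\vv)\,\vv(\cdot-nL)$. Then $t_{-n}=t_n$ by symmetry of $T_0$, and $\sum_nt_n=0$ by \eqref{exact}. Therefore
\[
\la T_0\vv_\mu,\vv_\mu\ra=-4\sum_{n\ge1}t_n\sin^2\frac{\mu nL}{2}.
\]
For $n\ge2$, Lemma \ref{lem:negl} gives $|t_n|\le CnL^Ce^{-\beta nL}$. It remains to prove
\begin{equation}\label{t1}
t_1=I(L)+O(L^Ce^{-2\beta L}).
\end{equation}
Put $v_0:=y_*'$ and $v_1:=y_*'(\cdot-L)$, and let $T_1$ be the translate of $T_*$ by $L$. Thus $T_*v_0=T_1v_1=0$. The functions $\vv-v_0$, $T_0\vv$ and $T_0v_0$ are negligible, so by symmetry $t_1=\int(T_0v_0)v_1+O(L^Ce^{-2\beta L})$. Write
\[
T_0=T_*+T_1-d(D)+\mathcal R .
\]
The first two terms contribute nothing to $\int(T_0v_0)v_1$, and the third contributes $I(L)$.

To estimate $\mathcal R$, let $\mathsf a$ be one of the coefficients and $\mathsf a_\infty$ its value at $y=0$. Since $E_0E_1\le e^{-\beta L}$, the difference $\mathsf a^\sharp:=\mathsf a-\mathsf a_*-\mathsf a_*(\cdot-L)+\mathsf a_\infty$ satisfies
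\[
|\mathsf a^\sharp|\le CL^{1/2}e^{-\beta L}+C\sum_{n\ne0,1}E_n,\qquad\text{hence}\qquad\int|\mathsf a^\sharp|E_0E_1\le CL^Ce^{-2\beta L}.
\]
This bounds the contribution of the local part of $\mathcal R$. With $\pi_0:=p_*-c$ and $\pi_1:=\pi_0(\cdot-L)$, the nonlocal part of $-\mathcal R$ is
\[
p^\sharp\,\cC p+(c+\pi_0+\pi_1)\,\cC p^\sharp+\pi_0\,\cC\pi_1+\pi_1\,\cC\pi_0 .
\]
The first two terms are bounded like the local ones. In the third, $\pi_1v_0$ and $\pi_0v_1$ are both $O(E_0E_1)$. In the fourth, $\cC(\pi_0v_0)=O(E_0^2)$ because $2\beta<\pi$, and $\pi_1v_1=O(E_1^2)$. Each term therefore contributes $O(L^Ce^{-2\beta L})$, and \eqref{t1} follows.
\end{proof}

\section{Perturbative Approach to the Small Eigenvalue}\label{sec:4}

In this section and in the next one we assume $P'(c)\ne0$, $|I(L)|\ge e^{-3\beta L/2}$ and $0<|\mu|\le\pi/L$. Since $|I(L)|\le CLe^{-\beta L}$, the number $\omega_\mu$ in \eqref{ommu} satisfies
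\begin{equation}\label{sizes}
|\omega_\mu|=o(|\mu|),\qquad |\mu|L^Ce^{-\beta L}=o(|\omega_\mu|)\quad\text{for every fixed }C .
\end{equation}
Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the product and the norm of $H^1_\mu$. Define the bounded operator $A(\omega)$ on $H^1_\mu$ by
\[
(A(\omega)f,g)=\la T(\omega)f,g\ra .
\]
Then $A(\omega)^*=A(\bar\omega)$. Since $\|D^{-1}\|=1/|\mu|$, the first relation in \eqref{sizes} gives
\begin{equation}\label{pert}
\|A(\omega)-A(0)\|=o(1)\qquad\text{for }|\omega|\le2|\omega_\mu| .
\end{equation}

\begin{lemma}[Spectral gap]\label{lem:gap}
There is $c_0>0$ such that, for large $L$ and all $\mu$, the spectrum of $A(0)$ in $(-\infty,c_0)$ consists of two simple eigenvalues. One is at most $-c_0$ and the other is $o(1)$.
\end{lemma}

\begin{proof}
Let $n_*$ be the eigenfunction of $T_*$ with negative eigenvalue. By (S3) and G\aa rding's inequality, $\int(T_*g)\bar g\ge c_1\|g\|_{H^1(\R)}^2$ for $g$ orthogonal to $n_*$ and $y_*'$, with $c_1>0$. Take periodic cutoffs at scale $L$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $|\alpha|\le L/8$ and $\chi_1=0$ for $L/4\le|\alpha|\le L/2$. For $f\in H^1_\mu$ the commutator bound gives
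\[
\la T_0f,f\ra=\la T_0\chi_1f,\chi_1f\ra+\la T_0\chi_2f,\chi_2f\ra+o(1)\|f\|^2 .
\]
On the support of $\chi_2$ the coefficients of $T_0$ are close to those of $d(D)$. By (S1) the second term is thus at least $c_2\|\chi_2f\|^2-o(1)\|f\|^2$, with $c_2>0$.

We can write $\chi_1f=g_\mu$ with $g$ supported in $[-L/4,L/4]$. For any such $g$,
\[
\la T_0g_\mu,g_\mu\ra=\int_\R(T_*g)\bar g+o(1)\|g\|_{H^1}^2 .
\]
Indeed the coefficients are close to those of $T_*$ on the support of $g$, and the terms with $n\ne0$ in \eqref{poisson} involve the kernel of $B(D)$ only at distances at least $L/2$.

It follows that $A(0)\ge c_0$ on a subspace of codimension two. Taking for $g$ a truncation of $n_*$, we find an eigenvalue at most $-c_0$, after reducing $c_0$ if necessary. Finally $\|\vv_\mu\|\to\|y_*'\|_{H^1(\R)}$ and $\|A(0)\vv_\mu\|=o(1)$ by \eqref{first}, so the second eigenvalue exists and is $o(1)$.
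\end{proof}

By \eqref{pert}, for $|\omega|\le2|\omega_\mu|$ the operator $A(\omega)$ has exactly one eigenvalue $\ee(\omega)$ in the disc of radius $c_0/2$. It is simple and analytic in $\omega$, and $\ee(\bar\omega)=\overline{\ee(\omega)}$. Let $\cP(\omega)$ be its Riesz projector. The inverse of $A(\omega)$ on $\ker\cP(\omega)$ is uniformly bounded. In particular $T(\omega)$ has a kernel if and only if $\ee(\omega)=0$.

\begin{lemma}[Scalar reduction]\label{lem:scalar}
There is an analytic function $N(\omega)=\|y_*'\|_{H^1(\R)}^2+o(1)$ such that
\begin{equation}\label{scalar}
N(\omega)\,\ee(\omega)=P'(c)\big(\omega_\mu^2-\omega^2\big)+o(|\omega_\mu|^2)\qquad\text{for }|\omega|\le2|\omega_\mu| .
\end{equation}
\end{lemma}

\begin{proof}
Let $V(\omega):=\vv_\mu-\im\omega\ww_\mu$. By Lemma \ref{lem:inter},
\begin{equation}\label{TV}
T(\omega)V(\omega)=T_0\vv_\mu+\im\omega(\gamma-T_0\ww)_\mu-\im\omega^2\Gamma\ww_\mu-\im\omega^2\cC D^{-1}y^\flat_\mu+\im\omega^3\Pi\ww_\mu .
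\end{equation}
Every term is $o(|\omega_\mu|)$ in $H^{-1}_\mu$. For the first this follows from \eqref{first} and \eqref{sizes}, for the second from Lemma \ref{lem:negl}, and for the others from $|\omega|\,\|D^{-1}\|=o(1)$. Hence
\begin{equation}\label{res}
\|A(\omega)V(\omega)\|=o(|\omega_\mu|).
\end{equation}
We now pair $T(\omega)V(\omega)$ with $V(\bar\omega)$. By \eqref{res} the component $-\im\bar\omega\ww_\mu$ contributes $o(|\omega_\mu|^2)$. The component $\vv_\mu$ contributes, by symmetry of the operators,
\[
\la T_0\vv_\mu,\vv_\mu\ra+\omega\la\Gamma\vv_\mu,\vv_\mu\ra-\im\omega\la\ww_\mu,T_0\vv_\mu\ra
-\omega^2\la\ww_\mu,\gamma_\mu\ra-\omega^2\la\cC y^\flat_\mu,y^\flat_\mu\ra+\omega^3\la\cC D^{-1}\ww_\mu,y^\flat_\mu\ra .
\]
By \eqref{band} and \eqref{sizes} the first term is $P'(c)\omega_\mu^2+o(|\omega_\mu|^2)$. By \eqref{first} and \eqref{sizes} the second, the third and the last are $o(|\omega_\mu|^2)$. By \eqref{poisson}, Lemma \ref{lem:negl} and \eqref{mass}, the remaining two add up to $-\omega^2(P'(c)+o(1))$. Thus $(A(\omega)V(\omega),V(\bar\omega))$ equals the right-hand side of \eqref{scalar}.

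Finally set $N(\omega):=(\cP(\omega)V(\omega),V(\bar\omega))$. By \eqref{res} we have $\|(1-\cP(\omega))V(\omega)\|=o(|\omega_\mu|)$, which gives the stated value of $N$. Moreover
\[
N(\omega)\ee(\omega)=\big(A(\omega)V(\omega),V(\bar\omega)\big)-\big((1-\cP(\omega))V(\omega),A(\bar\omega)V(\bar\omega)\big),
\]
and the last term is $o(|\omega_\mu|^2)$ by \eqref{res}.
\end{proof}

\section{Krein Signatures and Proof of the Main Results}\label{sec:5}

\subsection{Proof of Theorem \ref{thm:full}}

The wave $y_L$ was constructed in Lemma \ref{lem:exist}. By \eqref{scalar} and Rouch\'e's theorem, $\ee$ has exactly two zeros in $|\omega|<2|\omega_\mu|$, namely $\omega_\pm=\pm\omega_\mu(1+o(1))$. This proves item 1. Cauchy's estimate applied to \eqref{scalar}, and \eqref{scalar} at $\omega=0$, give
\begin{equation}\label{signs}
N\ee'(\omega_\pm)=-2P'(c)\,\omega_\pm(1+o(1)),\qquad N\ee(0)=-4I(L)\sin^2\frac{\mu L}{2}\,(1+o(1)).
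\end{equation}
By Lemma \ref{lem:gap}, the operator $A(0)$ is therefore invertible. It has two negative eigenvalues if $I(L)>0$, and one if $I(L)<0$.

\paragraph{The unstable cases.}
If $I(L)>0$ and $P'(c)>0$, then $\omega_\mu$ is purely imaginary, and one of the eigenvalues $\im\omega_\pm$ has positive real part.

Suppose $I(L)<0$, and take $\mu=\pi/L$. For real $\lambda\ge0$, the operator $T(-\im\lambda)=T_0-\im\lambda\Gamma+\lambda^2\Pi$ preserves real antiperiodic functions. On that real space $A(-\im\lambda)=A_0+K(\lambda)$, where $A_0$ is positive definite and $K(\lambda)$ is compact and continuous in $\lambda$. The Leray--Schauder degree of $A_0^{-1}A(-\im\lambda)$ is $-1$ at $\lambda=0$, because $A(0)$ has one negative eigenvalue. It is $+1$ for large $\lambda$, because the symmetric part $T_0+\lambda^2\Pi$ is then positive definite. So $T(-\im\lambda)$ has a kernel for some $\lambda>0$, which is an eigenvalue of $\cL_\mu$. This proves item 3.

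\paragraph{Spectral stability.}
Assume now $P'(c)<0$ and $I(L)>0$, and let $\mu\ne0$. Then $\omega_\mu$ is real. The zeros $\omega_\pm$ are real too, since $\ee(\bar\omega)=\overline{\ee(\omega)}$ and there is only one zero near each of $\pm\omega_\mu$. The flow of \eqref{second}, acting on pairs $U=(v,v_t)$, preserves the Hermitian form
\[
\cA(U,\tilde U):=\la T_0v,\tilde v\ra+\la\Pi v_t,\tilde v_t\ra .
\]
This form is nondegenerate and has exactly two negative squares. If $T(\omega)V=0$, then $U=(V,\im\omega V)$ evolves by the factor $e^{\im\omega t}$. Hence two such vectors, with frequencies $\omega$ and $\tilde\omega$, are $\cA$-orthogonal unless $\omega=\overline{\tilde\omega}$.

Let $V_\pm:=\cP(\omega_\pm)\vv_\mu$ and $U_\pm:=(V_\pm,\im\omega_\pm V_\pm)$. Using $T(\omega_\pm)V_\pm=0$ and \eqref{signs}, we find
\begin{equation}\label{krein}
\cA(U_\pm,U_\pm)=-\omega_\pm\la T'(\omega_\pm)V_\pm,V_\pm\ra=-\omega_\pm\ee'(\omega_\pm)\|V_\pm\|^2=2P'(c)\,\omega_\mu^2(1+o(1))<0 .
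\end{equation}
So $\cA$ is negative definite on the invariant plane $\mathcal N$ spanned by $U_\pm$. It is therefore positive definite on the $\cA$-orthogonal complement $\mathcal N^\perp$. An eigenvector $U$ with nonreal frequency would belong to $\mathcal N^\perp$ and satisfy $\cA(U,U)=0$, which is impossible. Thus $\sigma(\cL_\mu)\subset\im\R$ for $\mu\ne0$.

Consider $\mu=0$. The conserved form $\la\mathcal B\,\cdot,\cdot\ra$ of \eqref{L} is positive definite on a subspace of finite codimension. It vanishes on the span of all eigenvectors whose eigenvalues have positive real part, and likewise for negative real part. So $\cL_0$ has at most finitely many eigenvalues off $\im\R$, and by the analytic Fredholm theorem they are isolated and of finite multiplicity. Any such eigenvalue would persist for small $\mu\ne0$, which we have excluded. Hence $\sigma(\cL)\subset\im\R$.

\paragraph{Linear stability.}
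We now fix $L$, and allow constants to depend on $L$ but not on $\mu\ne0$. Then $|\omega_\pm|\simeq|\mu|$ and $|\ee(0)|\simeq\mu^2$. Define
\[
|U|_\mu^2:=\big(|A(0)|v,v\big)+\la\Pi v_t,v_t\ra .
\]
For $|\omega|\le2|\omega_\mu|$, Lemma \ref{lem:inter} gives $\|A(\omega)\vv_\mu\|\le C|\mu|$. So both $V_\pm$ and the eigenvector $V_0:=\cP(0)\vv_\mu$ of $A(0)$ are equal to $\vv_\mu+O(|\mu|)$ in $H^1_\mu$. It follows that $(|A(0)|V_\pm,V_\pm)\le C\mu^2$. Since $D^{-1}\vv_\mu$ is bounded, it also follows that $\la\Pi V_\pm,V_\pm\ra\le C$. Thus $|U_\pm|_\mu\le C|\mu|$. By \eqref{krein} and the orthogonality of $U_+$ and $U_-$, there is $c_3>0$, independent of $\mu$, such that
\[
\cA(U,U)\le-c_3|U|_\mu^2\qquad\text{on }\mathcal N .
\]
In the norm $|\cdot|_\mu$, the form $\cA$ is represented by a unitary involution. The plane $\mathcal N$ is the graph of a strict contraction from its negative to its positive eigenspace, and $\mathcal N^\perp$ is the graph of the adjoint contraction. Hence $\cA(U,U)\ge c_3|U|_\mu^2$ on $\mathcal N^\perp$. If $U'$ is the component of $U$ in $\mathcal N$, then $c_3|U'|_\mu^2\le|\cA(U,U')|\le|U|_\mu|U'|_\mu$, so the decomposition is uniformly bounded. The form $\cA$ is conserved on each of the two components, and we conclude that
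\begin{equation}\label{fiber}
|U(t)|_\mu\le C|U(0)|_\mu\qquad\text{for all }t\in\R,\ \ 0<|\mu|\le\pi/L .
\end{equation}
By Lemma \ref{lem:gap}, and since $V_0=e^{\im\mu\alpha}y_L'+O(|\mu|)$,
\[
\big(|A(0)|v,v\big)\simeq\inf_{b\in\mathbb C}\Big(\|v-b\,e^{\im\mu\alpha}y_L'\|^2+\mu^2|b|^2\Big).
\]
If $\hat\phi$ is supported in $[-\pi/L,\pi/L]$, the Bloch transform of $\phi y_L'$ is a constant multiple of $\hat\phi(\mu)e^{\im\mu\alpha}y_L'$. Integrating the square of \eqref{fiber} in $\mu$, we see that $\|v\|_{\rm mod}+\|G^{-1/2}v_t\|_{L^2}$ is bounded by a multiple of its initial value. Since $v_t=(pv)_\alpha+G\varphi$, this initial value is bounded by the right-hand side of \eqref{bound}. Item 2 is proved. \qed

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:kdv}}

The required solitary waves are provided by the following lemma, which is proved in Appendix \ref{app:sol}.

\begin{lemma}\label{lem:sol}
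Assume one of the following:
\begin{itemize}
\item[(a)] $a\in(0,1)\setminus\{a_*\}$ is fixed and $\kappa$ is large enough;
\item[(b)] $\kappa>1/3$ is fixed and $a>0$ is small enough.
\end{itemize}
Then there is a nondegenerate solitary wave $y_*$ with speed $c=\sqrt{1-a}$ and a rate $\beta$, such that
\[
I(L)=C_*e^{-\beta_0L}(1+o(1))\qquad\text{with}\qquad C_*>0,\quad\beta_0<3\beta/2 .
\]
In case (a), $P'(c)$ has the sign of $a-a_*$, and $\min y_*\to-a$, $\sup y_*\to0$ as $\kappa\to\infty$. In case (b), $P'(c)<0$, and $\min y_*=-a(1+o(1))$ as $a\to0$.
\end{lemma}

In both cases $I(L)\ge e^{-3\beta L/2}$ for all large $L$, so Theorem \ref{thm:full} applies. It gives stability when $P'(c)<0$ and instability when $P'(c)>0$. The statements on the depths follow from \eqref{close}. \qed

\appendix

\section{Linearization in conformal variables}\label{app:lin}

\paragraph{Proof of \eqref{L}.}
Let $(u_1,u_2)$ be the velocity on the surface in the frame of the wave, and let $l=(1+\eta_x^2)^{-3/2}$. In terms of the good unknown $\varphi=\hat\psi-u_2\hat\eta$, the linearization of \eqref{WW} is
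\[
\hat\eta_t=-(u_1\hat\eta)_x+G(\eta)\varphi,\qquad
\varphi_t=-u_1\varphi_x-\big(1+u_1(u_2)_x\big)\hat\eta+\kappa(l\hat\eta_x)_x .
\]
This follows from the shape derivative formula and holds at any amplitude; see \cite[Section 2]{HM} and \cite{La}. In the variable $\alpha$ we have $\pa_x=x_\alpha^{-1}\pa_\alpha$, $G(\eta)=x_\alpha^{-1}G$ and $u_1+\im u_2=-cz_\alpha/\rho$. This gives all the entries of \eqref{L} except $\cM$.

Put $\tau=\frac12\log\rho$. The displacement has normal component $v_n=\hat\eta\cos\theta=\rho^{-1/2}v$ and tangential component $\hat\eta\sin\theta$. Hence
\[
(l\hat\eta_x)_x=(\pa_s^2+\kk^2)v_n+\kk_s\hat\eta\sin\theta,\qquad
u_1(u_2)_x=\frac{c^2}{\rho}(\kk\cos\theta-\tau_s\sin\theta).
\]
Differentiating \eqref{F} gives $\kappa\kk_s=\sin\theta-c^2\tau_s/\rho$. Therefore
\[
\big(1+u_1(u_2)_x\big)\hat\eta-\kappa(l\hat\eta_x)_x=\Big(\cos\theta+\frac{c^2\kk}{\rho}-\kappa\kk^2-\kappa\pa_s^2\Big)v_n=\cM v .
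\]

\paragraph{The derivative of $F$.}
Let $\dot z=\dot x+\im\dot y$ be a variation of the conformal map, so that $\dot x_\alpha=\cC\dot y$. Write
\[
\dot z=z_\alpha(\vartheta+\im u),\qquad v:=\rho u=x_\alpha\dot y-y_\alpha\dot x .
\]
Then $\vartheta_\alpha=\cC u$ by \eqref{CR}, and with $v_n=\rho^{-1/2}v$,
\[
\dot\tau=\cC u-\theta_\alpha u+\vartheta\tau_\alpha,\qquad
\dot y=v_n\cos\theta+\vartheta y_\alpha,\qquad
\dot\kk=(\pa_s^2+\kk^2)v_n+\vartheta\kk_\alpha .
\]
The terms containing $\vartheta$ add up to $\vartheta\,\pa_\alpha F(y)$. So at a solution of \eqref{F},
\begin{equation}\label{DF}
DF(y)\dot y=T_0v .
\end{equation}
The choice $\dot z=z_\alpha-1$ gives $\dot y=v=y_\alpha$. Since $F$ commutes with translations, we obtain $T_0y_\alpha=0$.

\paragraph{Proof of Lemma \ref{lem:id}.}
For even $\dot y$ we take $\dot x$ odd. The map $\dot y\mapsto v$ then has the inverse $v\mapsto x_\alpha u+y_\alpha\vartheta$, where $u=v/\rho$ and $\vartheta$ is the odd primitive of $\cC u$. Both maps are bounded on the even functions of $H^{16}(\R)$, because the primitives grow at most like $|\alpha|^{1/2}$ and $y_*'$ decays exponentially. By (S3), $T_*$ is invertible on even functions. Now (i) follows from \eqref{DF}.

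For (ii), apply \eqref{CR} to $1-1/z_\alpha=1-x_\alpha/\rho+\im y_\alpha/\rho$. This gives $\cC q_*=c(1-x_\alpha/\rho)$. Since $\cC y_*=x_\alpha-1$, we get
\[
\gamma_*=c(1-1/\rho)=-\pa_cF .
\]
Take $\dot y=\pa_cy$, and let $\ww$ be the corresponding function $v$. Differentiating \eqref{F} in $c$ and using \eqref{DF}, we obtain $T_*\ww=\gamma_*$.

An integration by parts gives $\int\ww=\int\dot y+2\int\dot y\,\cC y_*$. The functions $\vartheta$ and $\dot x$ have the same limits at $\pm\infty$, so
\[
\int\ww/\rho=\int u=\int\cC u=\int\cC\dot y=\int\dot y .
\]
Hence $\int\gamma_*\ww=2c\int\dot y\,\cC y_*=P'(c)-\int y_*\cC y_*$. \qed

\section{Solitary waves of depression}\label{app:sol}

We prove Lemma \ref{lem:sol}. In both cases we set $X=\e\alpha$ for a small $\e>0$. Now $D$ acts in the variable $X$, and $\cC_\e:=\e D\coth(\e D)$. For fixed $m$ and $\hat\beta$, the operator $\cC_\e-1$ is $O(\e)$ from $H^{m+1,\hat\beta}$ to $H^{m,\hat\beta}$. After rescaling, \eqref{F} takes the form
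\begin{equation}\label{resc}
d_\e(D)Y+N_\e(Y)=0,
\end{equation}
where $N_\e$ vanishes to second order at $Y=0$.

\paragraph{The limit problem in case (a).}
Let $\kappa=\e^{-2}$ and $y(\alpha)=Y(X)$, and let $c$ vary near $\sqrt{1-a}$. Then
\begin{gather*}
x_\alpha=1+\cC_\e Y,\qquad\rho=x_\alpha^2+\e^2Y_X^2,\qquad\kappa\kk=\rho^{-3/2}\big(x_\alpha Y_{XX}-Y_X\cC_\e Y_X\big),\\
d_\e(\xi)=1-c^2+\xi^2\big(1-c^2\e^2B(\e\xi)\big).
\end{gather*}
At $\e=0$ we have $d_0=\xi^2+b^2$ with $b:=\sqrt{1-c^2}$. In terms of $h=1+Y$ and of the variable $x$ defined by $dx=h\,dX$, the equation becomes
\[
h_{xx}=h-1+\frac{c^2}{2}\Big(\frac1{h^2}-1\Big).
\]
It has an even homoclinic solution $h=1+Y_0$, which satisfies
\begin{equation}\label{homo}
h_x^2=\frac{(1-h)^2(h-c^2)}{h},\qquad c^2\le h<1,\qquad h(0)=c^2 .
\end{equation}

\paragraph{The limit problem in case (b).}
Let $a=\e^2$, $c^2=1-\nu\e^2$ with $\nu$ near $1$, and $y(\alpha)=\e^2Y(X)$. After division by $\e^4$,
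\[
d_\e(\xi)=\nu+\xi^2\big(\kappa-c^2B(\e\xi)\big),\qquad N_\e(Y)=\tfrac32Y^2+O(\e).
\]
The remainder is $O(\e)$ as an analytic map from bounded sets of $H^{20,\hat\beta}$ to $H^{18,\hat\beta}$. At $\e=0$ we have $d_0=(\kappa-\frac13)(\xi^2+b^2)$ with $b:=\sqrt{\nu/(\kappa-\frac13)}$. The even homoclinic solution is $Y_0=-\nu\operatorname{sech}^2(bX/2)$.

\paragraph{Conditions (S1) and (S2).}
Fix $\hat\beta:=3b/4$, with $b$ evaluated at the central value of the parameter $c$ or $\nu$. The kernel of $B(D)$ is positive, so $|B(\e\xi)|\le\frac13+O(\e^2)$ in the strip $|\mathrm{Im}\,\xi|\le2b$. In this strip we thus have $|d_\e(\xi)|\ge c_4|\xi|^2$ for large $|\xi|$, with $c_4>0$ independent of $\e$, and $d_\e\to d_0$ locally uniformly. For small $\e$ the only zeros of $d_\e$ in the strip are therefore two simple zeros $\pm\im b_\e$, with $b_\e\to b$. They are purely imaginary by symmetry. In particular (S1) holds.

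The operators $d_\e(D)^{-1}:H^{18,\hat\beta}\to H^{20,\hat\beta}$ are uniformly bounded. In case (a) they converge in norm. In case (b) they converge in norm as operators from $H^{20,\hat\beta}$ to itself, which suffices because $Y^2\in H^{20,\hat\beta}$. Hence in both cases the map
\[
Y\mapsto Y+d_\e(D)^{-1}N_\e(Y)
\]
converges as $\e\to0$, in the $C^1$ norm with respect to $Y$ and the parameter, on a neighborhood of $Y_0$ in $H^{20,\hat\beta}$.

The linearization of \eqref{resc} at $\e=0$ is a second order differential operator with asymptotic symbol $d_0$. Its decaying solutions are the multiples of the odd function $Y_0'$. Since $\hat\beta<b$, it is invertible on even functions in the weighted spaces. The implicit function theorem gives even solutions $Y_\e$ of \eqref{resc} which converge to $Y_0$ in $H^{20,\hat\beta}$, together with their derivatives in the parameter. This proves (S2) with $\beta=\e\hat\beta$. It also proves that $x_\alpha>0$, and the statements on the size of $y_*$.

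\paragraph{Condition (S3).}
In case (a) we have $\kk=O(\e^2)$. By \eqref{L} and \eqref{T0}, the quadratic form of $T_*$ in the variable $X$ converges in norm on $H^1$ to
\[
v\mapsto\int\Big(|f_x|^2+\Big(1-\frac{c^2}{h^3}\Big)|f|^2\Big)dx,\qquad f=v/h .
\]
In case (b) the same formulas give $\e^{-2}T_*=d_\e(D)+3Y_\e+O(\e)$ as forms on $H^1$. In both cases the limit is a Sturm--Liouville operator with positive essential spectrum. Its kernel is spanned by $Y_0'$, which has exactly one zero. So it has exactly one negative eigenvalue.

Conjugate the rescaled operators by $d_\e(D)^{-1/2}$ on both sides. The resulting bounded operators on $L^2$ converge in norm. For small $\e$ their spectrum below a fixed positive constant thus consists of two simple eigenvalues, one negative and one close to zero. The second is exactly zero, because $T_*y_*'=0$. This proves (S3).

\paragraph{The interaction function.}
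Let $f_\e:=d_\e(D)Y_\e=-N_\e(Y_\e)$. This function is real and even, it is $O(e^{-2\hat\beta|X|})$ uniformly in $\e$, and it converges to $f_0$. So $\hat f_\e$ is analytic for $|\mathrm{Im}\,\xi|<3b/2$, the number $\hat f_\e(\im b_\e)$ is real, and it converges to $\hat f_0(\im b)$.

This limit is not zero. Indeed $Y_0$ is a nonzero multiple of the convolution of $f_0$ with $e^{-b|X|}$. Hence $\lim_{X\to+\infty}e^{bX}Y_0(X)$ is a multiple of $\hat f_0(\im b)$, while $Y_0$ decays exactly at the rate $b$.

By \eqref{PI} and Plancherel's theorem, $I(L)$ is a positive multiple of
\[
-\frac1{2\pi}\int_\R\frac{\xi^2\hat f_\e(\xi)^2}{d_\e(\xi)}\,e^{\im\xi\e L}\,d\xi
=\frac{b_\e^2\,\hat f_\e(\im b_\e)^2}{-\im\, d_\e'(\im b_\e)}\,e^{-b_\e\e L}+O\big(e^{-5b\e L/4}\big).
\]
Here we have moved the contour to $\mathrm{Im}\,\xi=5b/4$. The denominator converges to $-\im d_0'(\im b)>0$. This gives the asymptotics of $I(L)$, with $C_*>0$ and $\beta_0=\e b_\e$. For small $\e$ we have $\beta_0<9\e b/8=3\beta/2$.

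\paragraph{The sign of $P'(c)$.}
In case (b), $\e^{-3}P$ converges in $C^1$, as a function of $\nu$, to $\int Y_0^2\,dX$. This is a positive multiple of $\nu^{3/2}$. Since $c$ decreases with $\nu$, we get $P'(c)<0$.

In case (a), $\e P(c)$ converges in $C^1$ to $Q(c):=c\int Y_0^2\,dX$. Using \eqref{homo} and the substitution $h=c^2\cosh^2t$,
\[
Q(c)=2c\int_{c^2}^1\frac{(1-h)\,dh}{\sqrt{h(h-c^2)}}=2c\big[(2-c^2)\artanh b-b\big].
\]
Since $db/dc=-c/b$ and $b^2=a$, we find
\[
Q'(c)=2\big[(3a-1)\artanh\sqrt a-3\sqrt a\,\big].
\]
This is negative for $a\le1/3$. On $(1/3,1)$ the function $\artanh\sqrt a$ increases to $+\infty$, while $3\sqrt a/(3a-1)$ decreases from $+\infty$. So \eqref{astar} has a unique solution $a_*$, and $Q'(c)$ has the sign of $a-a_*$. For $a\ne a_*$ and large $\kappa$, the same is true of $P'(c)$. \qed

\end{document}
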